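\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{qc_thm}{Random Quasiconvexity Theorem~\ref{qc_theorem}}
\newtheorem*{tame_thm}{Random Tameness Theorem~\ref{tame_theorem}}
\newtheorem*{imm_thm}{Random Immersion Theorem~\ref{imm_theorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\def\Z{\mathbb Z}
\def\Ex{{\bf E}}
\def\var{\textnormal{var}}
\def\til{\widetilde}

\begin{document}

\title{Quasiconvexity and tameness in random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which random groups in the few-relator model are locally quasiconvex. If $G$ has $k$ generators and at most $k-2$ long random relators, then with high probability every finitely generated subgroup of $G$ is quasiconvex, and therefore separable. The bound $k-2$ is sharp.

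With $k-1$ relators, we show that every finitely generated subgroup is quasiconvex or contains a virtual fiber or semi-fiber, and that the subgroup membership problem is solvable.
\end{abstract}

\maketitle

\section{Introduction}

The Tameness Theorem of Agol \cite{Agol_tame} and Calegari--Gabai \cite{CG}, together with Canary's Covering Theorem \cite{Canary}, describes every finitely generated subgroup of a closed hyperbolic $3$-manifold group: it is either quasiconvex or a virtual fiber. In a free group or a hyperbolic surface group only the first alternative occurs, and hyperbolic groups with this property are called {\em locally quasiconvex}. No such description is possible for hyperbolic groups in general. Rips \cite{Rips} showed that even a small cancellation group can have a finitely generated subgroup with unsolvable membership problem. Local quasiconvexity is also hard to verify, since it concerns subgroups of all ranks at once.

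This paper settles the question of which {\em random} groups with a fixed number of relators are locally quasiconvex. They are exactly those of negative Euler characteristic. Those of Euler characteristic zero turn out to satisfy a dichotomy like the one for $3$-manifolds.

\medskip

We work in the few-relator model. Fix $k\ge 2$ and $r\ge 1$, and let
$$G=\langle s_1,\dots,s_k \mid w_1,\dots,w_r\rangle,$$
where the $w_j$ are independent, uniformly random cyclically reduced words of length $n$. A property holds {\em with high probability} if its probability tends to $1$ as $n\to\infty$. The presentation complex $X$ has $\chi(X)=1-k+r$. With high probability $X$ is aspherical and $G$ is a nonelementary hyperbolic group. A subgroup $H$ is {\em quasiconvex} if geodesics in the Cayley graph with endpoints in $H$ stay within bounded distance of $H$.

Arzhantseva \cite{Arzhantseva}, extending her work with Ol'shanskii \cite{AO}, showed that subgroups of a generic group are quasiconvex provided their rank is bounded {\em before} $n$ is sent to infinity. For subgroups of arbitrary rank, Wise \cite[\S~17]{Wise_invitation} predicted that the sign of $\chi(X)$ is decisive. This has been confirmed for coherence, the weaker property that finitely generated subgroups are finitely presented. Kielak--Kropholler--Wilkes \cite{KKW} proved coherence when $\chi(X)<0$, and Fisher--Linton--S\'anchez-Peralta \cite{FLS} proved incoherence when $\chi(X)>0$. Donoso-Echenique and Silva \cite{DS} showed that the first $L^2$-Betti number vanishes when $\chi(X)\ge 0$; by \cite{KKW} this makes $G$ virtually free-by-cyclic, hence coherent, when $\chi(X)=0$. Local quasiconvexity is known for $r=1$ and $k\ge 3$. There it follows from Linton's characterization of locally quasiconvex one-relator groups \cite{Linton} and the generic value of the primitivity rank \cite{Puder}. To our knowledge every case with $2\le r\le k-2$ was open.

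\begin{qc_thm}
If $r\le k-2$, then with high probability every finitely generated subgroup of $G$ is quasiconvex. If $r\ge k-1$, then with high probability some finitely generated subgroup is not.
\end{qc_thm}

The new assertion is the first; the second is a consequence of \cite{DS}. It follows that a random group of negative Euler characteristic is subgroup separable, and that any two of its finitely generated subgroups have finitely generated intersection.

Our second theorem identifies the only source of distortion in the borderline case. Call a finitely generated subgroup $K$ a {\em virtual semi-fiber} if some finite index subgroup of $G$ is an ascending HNN extension with base $K$. We allow the monodromy to be surjective, so that virtual fibers are included.

\begin{tame_thm}
If $r=k-1$, then with high probability:
\begin{enumerate}
\item every finitely generated subgroup of $G$ is quasiconvex or contains a virtual semi-fiber; and
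\item there is an algorithm which, given words $g,h_1,\dots,h_\rho$, decides whether $g\in\langle h_1,\dots,h_\rho\rangle$ in $G$.
\end{enumerate}
\end{tame_thm}

This appears to be new even for two generators and one relator. Both subgroup tameness and the membership problem are listed as open for mapping tori of free groups in \cite[\S~1]{Linton}.

\medskip

The two theorems rest on an inequality for the number of closed paths labeled by a random word in a finite folded graph. Its simplest consequence is the following.

\begin{imm_thm}
For any $k\ge 2$ and $r\ge 1$ the following holds with high probability. Let $Y\to X$ be a combinatorial immersion of a finite connected complex with $D\ge 1$ two-cells, no free edges and no vertices of valence $1$. Then
$$\chi(Y)/D\le \chi(X)/r,$$
with equality if and only if $Y\to X$ is a covering.
\end{imm_thm}

Thus $X$ has nonpositive immersions in the sense of Wise \cite{Wise_npi} when $\chi(X)\le 0$, and negative immersions when $\chi(X)<0$. Inequalities of this type go back to Helfer--Wise \cite{HeW} and Louder--Wilton \cite{LW1,LW2} for one relator. See Wilton \cite{Wilton} for the associated curvature invariants, and Ta Shma \cite{TaShma} for recent work on counting cycles and certifying negative immersions.

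The main difficulty is that the graph may depend on the relator and may be arbitrarily large, so there is no union bound over graphs. Instead we regard all the closed paths together as a single point moving in a Euclidean space. We show that the position of such a point says almost nothing about the next letter of the relator, whatever the dimension. This forces nearly all heavily visited vertices to have full valence. The lightly visited part of the graph is controlled by the rarity of long subwords.

\section{The random relator}\label{word_section}

\subsection{Frequencies}

Let $w=a_1\cdots a_n$ be a random cyclically reduced word, with indices read mod $n$. A {\em letter} is one of the $2k$ symbols $s_i^{\pm 1}$. We think of the {\em time} $t\in\Z/n$ as lying between $a_t$ and $a_{t+1}$. The {\em frequency} $p(u)$ of a word $u$ is the proportion of times $t$ with $a_{t+1}\cdots a_{t+|u|}=u$.

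A uniformly random reduced word is produced by an irreducible Markov chain on the letters. It is cyclically reduced with probability at least $2/3$, because at most one of the $2k-1$ choices for its last letter is forbidden. So by the law of large numbers, for each fixed nonempty reduced word $u$,
\begin{equation}\label{lln}
p(u)\to \frac 1{2k(2k-1)^{|u|-1}}\quad\text{in probability.}
\end{equation}

We need one fact about short subwords and one about long subwords. Much finer estimates on both scales were obtained by Calegari--Walker \cite[\S~2]{CW}; the crude forms below suffice here.

For a function $f$ from $\Z/n$ to a Euclidean space, write $\Ex f$ for its average, and put $\|f\|^2=\Ex|f|^2$.

\begin{lemma}\label{correlation_lemma}
Fix $\ell\ge 1$. With high probability the following holds. Let $f,g$ be functions from $\Z/n$ to a Euclidean space with $\Ex f=\Ex g=0$. Suppose $f(t)$ depends only on the $\ell$ letters before $t$, and $g(t)$ only on the $\ell$ letters after $t$. Then
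$$\Ex\langle f,g\rangle\le \tfrac12\|f\|\,\|g\|.$$
\end{lemma}
\begin{proof}
By Cauchy--Schwarz over the coordinates, it is enough to treat real valued functions. The best constant is then the operator norm of the matrix
$$\frac{p(uv)-p(u)p(v)}{\sqrt{p(u)p(v)}}$$
indexed by reduced words $u,v$ of length $\ell$. This norm is continuous in the frequencies near their limits \eqref{lln}. So it suffices to bound it by $1/3$ when $uv$ is a uniformly random reduced word.

In that case let $a$ be the last letter of $u$ and $b$ the first letter of $v$. Let $\bar f(a)$ and $\bar g(b)$ be the corresponding conditional means; each sums to zero over the letters. Given $a$ and $b$, the words $u$ and $v$ are independent. Hence the mean of $fg$ is
$$\frac 1{2k(2k-1)}\sum_{b\ne a^{-1}}\bar f(a)\bar g(b)=-\frac 1{2k(2k-1)}\sum_a\bar f(a)\bar g(a^{-1}),$$
which has absolute value at most $\|f\|\,\|g\|/(2k-1)$.
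\end{proof}

\begin{lemma}\label{long_lemma}
For every $0<\eta\le 1/2$ there is an $L\ge 1$ so that, with high probability, $|u|\,p(u)\le\eta$ for all words $u$ with $L\le |u|\le \eta n$.
\end{lemma}
\begin{proof}
Let $\ell\le\eta n$, and fix two distinct times. After a rotation, which preserves the law of $w$, the subwords of length $\ell$ following these times both lie in the linear word $a_1\cdots a_n$. If they agree, each letter of the later one is determined by an earlier letter. For a random reduced word this has probability at most $3^{-\ell}$, so for $w$ it has probability at most $\frac32 3^{-\ell}$.

Suppose $|u|=\ell$ and $\ell p(u)>\eta$. Then $u$ occurs more than $\eta n/\ell\ge 1$ times, so at least $\eta^2n^2/2\ell^2$ ordered pairs of distinct times are followed by equal subwords of length $\ell$. By Markov's inequality, the probability that such a $u$ exists is at most $3\ell^2 3^{-\ell}/\eta^2$. This bound is independent of $n$ and summable in $\ell$.

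Choose $L$ so that $\ell 3^{-\ell}<\eta$ for $\ell\ge L$. For each fixed $\ell\ge L$ the same probability tends to $0$, by \eqref{lln}. By dominated convergence, so does its sum over $L\le\ell\le\eta n$.
\end{proof}

\subsection{Trajectories}

\begin{definition}
A {\em trajectory} for $w$ is a map $t\mapsto\xi_t$ from $\Z/n$ to a Euclidean space such that
$$|\xi_{s+1}-\xi_{t+1}|=|\xi_s-\xi_t|\quad\text{whenever } a_{s+1}=a_{t+1}.$$
Write $\var(\xi)=\|\xi-\Ex\xi\|^2$, and let $\xi^a$ be the average of $\xi_t$ over the times $t$ with $a_{t+1}=a$.
\end{definition}

The next proposition is the heart of the argument. It applies to all trajectories simultaneously, in all dimensions.

\begin{proposition}\label{trajectory_proposition}
For every $\epsilon>0$, with high probability every trajectory for $w$ satisfies
$$\sum_a p(a)\,|\xi^a-\Ex\xi|^2\le\epsilon\,\var(\xi).$$
\end{proposition}
\begin{proof}
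Choose $b$ with $(3/4)^b\le\epsilon$, and assume the conclusion of Lemma~\ref{correlation_lemma} for all $\ell\le 2^b$. Translate so that $\Ex\xi=0$.

The {\em $(i,j)$-window} at time $t$ consists of the $i$ letters before $t$ and the $j$ letters after it. Let $\xi^{i,j}$ be the conditional expectation of $\xi$ given this window. Choose $t$ uniformly, and then choose $s$ uniformly among the times with the same $(i,j)$-window. Averaging over such pairs gives
$$\|\xi\|^2-\|\xi^{i,j}\|^2=\tfrac12\Ex|\xi_s-\xi_t|^2.$$
If $j\ge 1$, the shift $(s,t)\mapsto(s+1,t+1)$ takes the law of this pair to the law of the corresponding pair for $(i+1,j-1)$-windows. It preserves $|\xi_s-\xi_t|$, since $a_{s+1}=a_{t+1}$. Therefore $\|\xi^{i,j}\|^2$ depends only on $i+j$. Call it $q_{i+j}$.

Now put $f=\xi^{\ell,0}$, $g=\xi^{0,\ell}$ and $h=\xi^{\ell,\ell}$, where $\ell\le 2^b$. Both $f$ and $g$ are orthogonal projections of $h$, so $\Ex\langle h,f+g\rangle=2q_\ell$. By Lemma~\ref{correlation_lemma}, $\|f+g\|^2\le 3q_\ell$. Cauchy--Schwarz gives $4q_\ell^2\le 3q_\ell q_{2\ell}$, so that
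$$q_\ell\le\tfrac34 q_{2\ell}.$$
Iterating, $q_1\le(3/4)^b q_{2^b}\le\epsilon\,\var(\xi)$. Finally, $q_1=\|\xi^{0,1}\|^2$ is the sum to be estimated.
\end{proof}

\begin{remark}
Proposition~\ref{trajectory_proposition} is a finite analogue of double ergodicity with coefficients, due to Burger--Monod \cite{BM} and Kaimanovich \cite{Kaimanovich}. In our setting that theorem says that an equivariant measurable map from pairs of boundary points of a free group to a separable Hilbert space is essentially constant.
\end{remark}

\section{Folded graphs and small cancellation}\label{background_section}

Here we collect the deterministic tools. They come from Stallings \cite{Stallings} and from small cancellation theory, for which we follow McCammond--Wise \cite{MW_fans}.

\subsection{Graphs}

The oriented edges of our graphs are labeled by letters, and reversing an edge inverts its label. A graph is {\em folded} if the edges leaving each vertex have distinct labels. In a folded graph a path is determined by its label and its initial vertex. Any finite graph can be folded by repeatedly identifying two edges with the same label and initial vertex, and this is surjective on $\pi_1$.

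A vertex of a folded graph is {\em full} if it has valence $2k$, and is a {\em branch vertex} if it has valence at least $3$. A {\em core graph} is a finite connected folded graph in which all valences are at least $2$. Unless it is a circle, a core graph is a union of {\em arcs}: paths joining branch vertices, whose interior vertices have valence $2$.

A {\em $w$-cycle} is a closed path labeled $w$. It is an immersed loop, since $w$ is cyclically reduced; its subpaths are always understood cyclically. A {\em cycle} is a $w_j$-cycle for some $j$.

\subsection{Small cancellation}

A {\em reading} is a choice of a relator, a time, and a direction. The presentation satisfies $C''(\lambda)$ if no word of length at least $\lambda n$ can be read starting from two different readings. For each fixed $\lambda>0$ this holds with high probability; see \cite{AO} or \cite[\S~2.1]{KKW}. For the rest of this section we assume $C''(\lambda)$, where $1/n\le\lambda\le 1/20$.

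\begin{lemma}\label{private_lemma}
Let $c$ be a cycle in a core graph. Let $\sigma$ be a subpath of $c$ with length between $\lambda n$ and $n$, whose interior vertices have valence $2$. Then each edge of $\sigma$ is traversed exactly once by $c$, and is not traversed by any other cycle.
\end{lemma}
\begin{proof}
An immersed loop traversing an edge of $\sigma$ must run along all of $\sigma$, forwards or backwards. So each traversal of this edge by a cycle gives a reading of the label of $\sigma$. There is only one such reading. Since the graph is folded, it determines the cycle and the traversal.
\end{proof}

Put $m=\lceil 3\lambda n\rceil$, so that $m\le 4\lambda n$. A {\em long word} is a cyclic subword $u$ of some $w_j^{\pm1}$ of length $n-m$. It has a unique {\em complement} $\hat u$ of length $m$, for which $u\hat u$ is a cyclic permutation of $w_j^{\pm1}$. A word, or a path with that label, is {\em taut} if it is reduced and contains no long word. Geodesic words are taut.

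\begin{lemma}\label{ladder_lemma}
A nonempty taut word is nontrivial in $G$. Two taut paths in the Cayley graph with the same endpoints lie within distance $n$ of each other.
\end{lemma}
\begin{proof}
We use the following form of Greendlinger's lemma \cite[Thm.~9.4]{MW_fans}. A reduced disk diagram over a $C(6)$ presentation is a single vertex, a single $2$-cell or a ladder, or else it has at least three spurs or shells. Here a {\em spur} is an edge with an endpoint of valence $1$, and its {\em outer path} runs out and back along it. A {\em shell} is a $2$-cell whose boundary consists of an {\em outer path} in the boundary of the diagram and at most three pieces. A {\em ladder} is a linear chain of $2$-cells and edges, with a spur or shell at each end.

The outer path of a shell has length at least $n-3\lambda n\ge n-m$. So no outer path is taut. Take a reduced diagram bounded by two taut paths. Each outer path must have one of their two common endpoints in its interior, so there are at most two spurs or shells. The diagram is therefore a vertex, a $2$-cell, or a ladder with the two paths as its sides. In the last case every cell of the chain meets both sides. This proves the second claim.

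If the boundary is a single nonempty taut path, there is room for only one spur or shell. The diagram is then a single $2$-cell, whose boundary is not taut. This proves the first claim.
\end{proof}

\subsection{Saturated graphs}

A {\em gap} in a folded graph is a path labeled by a long word $u$ which does not extend to a closed path labeled $u\hat u$. A folded graph is {\em saturated} if it has no gaps. A based graph {\em represents} the subgroup of $G$ consisting of the labels of loops at the basepoint.

\begin{lemma}\label{saturated_lemma}
Let $\Gamma$ be a saturated based graph representing $H$.
\begin{enumerate}
\item Every path in $\Gamma$ can be replaced by a taut path with the same endpoints and the same value in $G$.
\item If $\Gamma$ is finite, then $H$ is quasiconvex.
\item If $\Gamma$ is connected, then it embeds in the Schreier graph of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
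For (1), take a shortest path with the given endpoints and value. Its label is reduced because $\Gamma$ is folded. It contains no long word $u$, because $u$ could be replaced by $\hat u^{-1}$.

For (2), represent $h\in H$ by a taut loop. Its lift to the Cayley graph stays within distance $|\Gamma|$ of $H$, where $|\Gamma|$ is the number of vertices. By Lemma~\ref{ladder_lemma}, any geodesic from $1$ to $h$ stays within distance $n$ of this lift.

For (3), two vertices with the same image in the Schreier graph are joined by a path whose label is trivial in $G$. By (1) and Lemma~\ref{ladder_lemma} they coincide. Injectivity on edges follows since $\Gamma$ is folded.
\end{proof}

\section{Counting cycles}\label{cycle_section}

In this section we bound the number of cycles in a core graph by its Euler characteristic. From now on
$$\eta=\frac 1{40k^2},\qquad \lambda=\frac\eta5.$$

\subsection{Pinned cycles}

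Some hypothesis on the cycles is needed, since a circle labeled $w$ has Euler characteristic zero.

\begin{definition}
A cycle in a core graph is {\em pinned} if each of its subpaths of length $\lceil\eta n\rceil$ has a branch vertex in its interior.
\end{definition}

Suppose we are given a core graph $\Gamma$ and a set of $d\ge 0$ distinct $w$-cycles in it. Let $A_t$ be the set of vertices they occupy at time $t$. Since $\Gamma$ is folded, $|A_t|=d$. The {\em mass} $\mu(x)$ of a vertex $x$ is the proportion of times $t$ with $x\in A_t$. Thus $0\le\mu\le 1$ and $\sum_x\mu(x)=d$.

Let $B$ be the number of branch vertices which are not full, and put
$$U=\sum_{x\text{ full}}(1-\mu(x)),\qquad M=\sum_{x\text{ not full}}\mu(x).$$
All three numbers vanish if $\Gamma$ covers the rose and a cycle of the set starts at every vertex.

\begin{proposition}\label{cycle_proposition}
With high probability, a random cyclically reduced word $w$ has the following property. For every core graph $\Gamma$ and every set of $d$ pinned $w$-cycles in $\Gamma$,
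$$M\le\frac{B+U}{4k}\qquad\text{and}\qquad -\chi(\Gamma)\ge(k-1)d+\frac{B+U}4.$$
\end{proposition}

\subsection{Heavy and light vertices}

We estimate $M$ by separating vertices of large and small mass. For the latter we bound the mass carried by one arc and then count arcs. The analogous conversion of edge lengths into Euler characteristic for fatgraphs appears in \cite[\S~3.3]{CW}.

\begin{proof}[Proof of Proposition~\ref{cycle_proposition}]
Take $L$ from Lemma~\ref{long_lemma} and put $\delta=\eta/L$, so that $\delta\le\eta\le 1/16k$. Choose $\epsilon>0$ with
$$(16k^2/\delta+512k^2\eta)\,\epsilon\le\eta.$$
With high probability $w$ satisfies the conclusions of Lemma~\ref{long_lemma} and Proposition~\ref{trajectory_proposition}, and $p(a)\ge 1/4k$ for every letter $a$. Nothing more about $w$ will be used.

Let $\xi_t$ be the indicator function of $A_t$, regarded as a vector indexed by the vertices. Suppose $a_{s+1}=a_{t+1}=a$. Following the edge labeled $a$ is an injective map on $A_s\cup A_t$, which takes $A_s$ onto $A_{s+1}$ and $A_t$ onto $A_{t+1}$. So $\xi$ is a trajectory. Its mean is $\mu$, and
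$$\var(\xi)=\sum_x\mu(x)(1-\mu(x))\le U+M.$$
Let $\nu(x,a)$ be the proportion of times $t$ with $x\in A_t$ and $a_{t+1}=a$. Then $\xi^a(x)=\nu(x,a)/p(a)$. Since $p(a)\le 1$, Proposition~\ref{trajectory_proposition} gives
\begin{equation}\label{square_bound}
\sum_{x,a}\bigl(\nu(x,a)-p(a)\mu(x)\bigr)^2\le\epsilon(U+M).
\end{equation}
There are three contributions to $M$.

\smallskip
{\em Non-full vertices of mass at least $\delta$.} At such a vertex $x$ some letter $a$ is missing, so $\nu(x,a)=0$. The corresponding term of \eqref{square_bound} is at least $\delta\mu(x)/16k^2$. So these vertices have total mass at most $16k^2\epsilon(U+M)/\delta$.

\smallskip
{\em Non-full branch vertices of mass less than $\delta$.} These have total mass at most $\eta B$.

\smallskip
{\em Vertices of valence $2$ with mass in $(0,\delta)$.} Each of these lies on a pinned cycle, and therefore in the interior of an arc of length $\ell<\eta n$. Call such an arc {\em light}. All its interior vertices have the same mass $\mu_0<\delta$, and $n\mu_0$ is the number of traversals of the arc by the cycles. A traversal in a given direction is determined by the time at which it starts. So if the arc has label $u$, then $\mu_0\le p(u)+p(u^{-1})$. If $\ell\ge L$, Lemma~\ref{long_lemma} gives $\ell\mu_0\le 2\eta$. If $\ell<L$, then $\ell\mu_0\le L\delta=\eta$. Thus the interior of each light arc has mass at most $2\eta$.

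To count light arcs, orient each one and record its initial vertex $x$ and first letter $a$. The pair $(x,a)$ determines the arc, and $\nu(x,a)<\delta$. At most $2kB$ pairs have $x$ not full. There are at most $2U$ full vertices of mass at most $1/2$, accounting for at most $4kU$ pairs. For every remaining pair,
$$p(a)\mu(x)-\nu(x,a)\ge \frac1{8k}-\frac1{16k}=\frac1{16k},$$
so by \eqref{square_bound} there are at most $256k^2\epsilon(U+M)$ of them.

\smallskip
Adding the three contributions and using the choice of $\epsilon$, we get
$$M\le\eta B+2\eta(2kB+4kU)+\eta(U+M).$$
Hence $(1-\eta)M\le 9k\eta(B+U)$. Since $\eta=1/40k^2\le 1/10$, this gives $M\le(B+U)/4k$.

Finally, the number of full vertices is $d+U-M$. Therefore
$$-\chi(\Gamma)=\sum_x\Bigl(\frac{\text{valence}(x)}2-1\Bigr)\ge(k-1)(d+U-M)+\frac B2.$$
As $(k-1)M\le(B+U)/4$, the second inequality follows.
\end{proof}

\subsection{The Random Immersion Theorem}

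Call the presentation {\em good} if $\lambda n\ge 1$, it satisfies $C''(\lambda)$, and each relator contains every letter and satisfies the conclusion of Proposition~\ref{cycle_proposition}. A random presentation is good with high probability, and we assume from now on that ours is good.

Suppose a core graph $\Gamma$ contains $D'$ distinct pinned cycles. Apply Proposition~\ref{cycle_proposition} to the $w_j$-cycles among them, and write $U_j,M_j$ for the resulting values of $U,M$. Averaging over $j$ gives
\begin{equation}\label{averaged}
-\chi(\Gamma)\ge\frac{k-1}{r}D'+\frac1{4r}\sum_{j=1}^r(B+U_j).
\end{equation}

An edge of a $2$-complex is {\em free} if the attaching maps of the $2$-cells traverse it exactly once in total.

\begin{theorem}[Random Immersion Theorem]\label{imm_theorem}
For any $k\ge 2$ and $r\ge 1$ the following holds with high probability. Let $Y\to X$ be a combinatorial immersion of a finite connected complex with $D\ge 1$ two-cells, no free edges and no vertices of valence $1$. Then
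$$\chi(Y)/D\le \chi(X)/r,$$
with equality if and only if $Y\to X$ is a covering.
\end{theorem}
\begin{proof}
The $1$-skeleton $\Gamma$ of $Y$ is a core graph, and the $2$-cells are attached along distinct cycles. These are pinned, since otherwise Lemma~\ref{private_lemma} would produce a free edge. By \eqref{averaged},
$$\chi(Y)=\chi(\Gamma)+D\le\frac{\chi(X)}rD-\frac1{4r}\sum_j(B+U_j).$$
This proves the inequality, and coverings give equality.

Conversely, equality forces $B=U_j=0$ for all $j$, and hence $M_j=0$. So every vertex on a $2$-cell is full, and every full vertex has mass $1$ for every relator. Since $w_1$ contains every letter, each neighbor of a full vertex lies on a $2$-cell, and is therefore full. Thus all vertices are full, and at each of them starts the boundary of a $2$-cell for each relator. This says that $Y\to X$ is a covering.
\end{proof}

\section{Quasiconvexity}\label{qc_section}

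We are now ready for the first theorem of the introduction.

\begin{theorem}[Random Quasiconvexity Theorem]\label{qc_theorem}
If $r\le k-2$, then with high probability every finitely generated subgroup of $G$ is quasiconvex. If $r\ge k-1$, then with high probability some finitely generated subgroup is not.
\end{theorem}

Given a subgroup, we try to build a saturated graph for it by closing gaps and folding. Procedures of this kind are used in \cite{AO} and in the perimeter method of McCammond--Wise \cite{MW_perimeter}. The issue is termination. The complexes that arise have free edges, so Theorem~\ref{imm_theorem} does not apply directly. But almost all of their cycles are pinned, and this is enough.

\subsection{Completion}

Let $H=\langle h_1,\dots,h_\rho\rangle$ with $\rho\ge 1$. Let $\Gamma_0$ be the based graph obtained by folding a wedge of loops labeled $h_1,\dots,h_\rho$, and let $N$ be its number of edges.

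If $\Gamma_{i-1}$ has a gap, labeled $u$ say, attach a new path labeled $\hat u$ from the end of the gap to its start, and fold. Call the result $\Gamma_i$. After rotating and possibly reversing it, the closed path $u\hat u$ becomes a cycle $c_i$ in $\Gamma_i$. We obtain a sequence of based maps
$$\Gamma_0\to\Gamma_1\to\Gamma_2\to\cdots$$
which stops only when it reaches a saturated graph. Each $\Gamma_i$ represents $H$.

The distinct cycles among the images of $c_1,\dots,c_i$ in $\Gamma_i$ will be called the {\em marked cycles}. Note that $\Gamma_i$ is the union of its marked cycles and the image of $\Gamma_0$. For $i\ge 1$, repeatedly deleting vertices of valence $1$ from $\Gamma_i$ leaves a core graph $\Gamma_i'$. It has the same Euler characteristic and contains all the marked cycles.

\begin{lemma}\label{unpinned_lemma}
At most $N$ marked cycles fail to be pinned in $\Gamma_i'$.
\end{lemma}
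\begin{proof}
Let $c$ be a marked cycle which is not pinned. It has a subpath $\sigma$ of length $\lceil\eta n\rceil>m$ with no interior branch vertex. By Lemma~\ref{private_lemma}, no edge of $\sigma$ lies on another marked cycle.

Let $j$ be least such that $c$ is the image of $c_j$. All but $m$ of the $n$ edges of $c_j$ come from $\Gamma_{j-1}$, so some edge $e$ of $\sigma$ is in the image of $\Gamma_{j-1}$. That image is the union of the images of $\Gamma_0$ and of $c_1,\dots,c_{j-1}$. By the choice of $j$, the latter are marked cycles different from $c$. So $e$ is in the image of $\Gamma_0$. Different cycles $c$ give different edges $e$, and the lemma follows.
\end{proof}

\begin{lemma}\label{budget_lemma}
Let $i\ge 1$, and let $D$ be the number of marked cycles in $\Gamma_i$. Define $B$ and $U_j$ using $\Gamma_i'$ and its pinned marked cycles. Then
$$(k-1-r)D+\frac14\sum_j(B+U_j)\le C_0,\quad\text{where } C_0=r(\rho-1)+(k-1)N.$$
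\end{lemma}
\begin{proof}
Let $Y_i$ be obtained from $\Gamma_i$ by attaching a $2$-cell along each marked cycle, and let $Y_0=\Gamma_0$. Attaching the path $\hat u$ together with a $2$-cell along $u\hat u$ does not change the fundamental group. Folding, and identifying $2$-cells with the same boundary, are surjective on fundamental groups. By induction $\pi_1(Y_i)$ is generated by $\rho$ elements. Hence
$$1-\rho\le\chi(Y_i)=\chi(\Gamma_i')+D.$$
Now apply \eqref{averaged}, with $D'\ge D-N$ by Lemma~\ref{unpinned_lemma}, and multiply by $r$.
\end{proof}

\subsection{Proof of quasiconvexity}

\begin{proof}[Proof of Theorem~\ref{qc_theorem}]
Suppose $r\le k-2$. By Lemma~\ref{budget_lemma} each $\Gamma_i$ has at most $C_0$ marked cycles, and so at most $N+nC_0$ edges. If the sequence did not stop, two terms $\Gamma_i,\Gamma_j$ with $i<j$ would be isomorphic as based labeled graphs. There is at most one based, label preserving map between two connected folded graphs, so the map $\Gamma_i\to\Gamma_j$ would be an isomorphism. But this map takes the gap closed at step $i+1$ to a path which is not a gap. So the sequence stops at a finite saturated graph, and $H$ is quasiconvex by Lemma~\ref{saturated_lemma}.

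Suppose $r\ge k-1$. With high probability the first $L^2$-Betti number of $G$ vanishes \cite[Thm.~A]{DS}, and $G$ is virtually compact special \cite{Wise_cubulating,Agol_haken}. As observed in \cite{DS}, Kielak's fibering theorem \cite{Kielak} then gives a finite index subgroup which maps onto $\Z$ with finitely generated kernel. The kernel is infinite because $G$ is nonelementary. An infinite normal subgroup of infinite index in a hyperbolic group is not quasiconvex \cite{GMRS}.
\end{proof}

\begin{corollary}
If $r\le k-2$, then with high probability $G$ is subgroup separable, and the intersection of any two finitely generated subgroups of $G$ is finitely generated.
\end{corollary}
\begin{proof}
Quasiconvex subgroups of a virtually compact special hyperbolic group are separable \cite{HaW}. The intersection of two quasiconvex subgroups is quasiconvex, hence finitely generated \cite{Short}.
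\end{proof}

\section{Euler characteristic zero}\label{tame_section}

When $r=k-1$ the completion may run forever. We show that it then grows along finitely many periodic ends.

\begin{theorem}[Random Tameness Theorem]\label{tame_theorem}
If $r=k-1$, then with high probability:
\begin{enumerate}
\item every finitely generated subgroup of $G$ is quasiconvex or contains a virtual semi-fiber; and
\item there is an algorithm which, given words $g,h_1,\dots,h_\rho$, decides whether $g\in\langle h_1,\dots,h_\rho\rangle$ in $G$.
\end{enumerate}
\end{theorem}

Once we have cross sections of bounded size, the argument is a combinatorial version of the Covering Theorem \cite{Canary}, with Dunwoody's tracks \cite{Dunwoody} in the role of surfaces. We keep the notation of \S~\ref{qc_section}, and assume $r=k-1$ throughout.

\subsection{Narrow cuts}

\begin{lemma}\label{frontier_lemma}
The number of non-full vertices of $\Gamma_i$ is bounded by a constant $C$ independent of $i$.
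\end{lemma}
\begin{proof}
By Lemma~\ref{budget_lemma} and Proposition~\ref{cycle_proposition}, $\sum_jM_j\le C_0/k$. A non-full vertex on a pinned marked cycle contributes at least $1/n$ to this sum. Every other vertex lies in the image of $\Gamma_0$, or on one of at most $N$ marked cycles which are not pinned. So $C=nC_0+nN+N+1$ will do.
\end{proof}

Close the gaps in the order in which they appear, skipping those which have been closed in the meantime. Let $\Gamma_\infty$ be the direct limit of the sequence, or its last term if it stops. It is connected and folded, and represents $H$. It is saturated, since every finite path in it comes from some $\Gamma_i$. By Lemma~\ref{saturated_lemma} it is a subgraph of the Schreier graph $\Sigma$ of $H$, and if it is finite then $H$ is quasiconvex. Until the end of \S~\ref{periodic_subsection} we assume that $\Gamma_\infty$ is infinite.

Let $Z_i$ be the image of $\Gamma_i$ in $\Gamma_\infty$. The $Z_i$ are finite connected subgraphs, increasing to $\Gamma_\infty$, and each has at most $C$ non-full vertices. So $\Gamma_\infty$ has at most $C$ non-full vertices. We consider only those $i$ for which $Z_i$ contains them all.

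Let $O_i$ be the infinite set of vertices of $\Gamma_\infty$ outside $Z_i$. These vertices are full, so every edge of $\Sigma$ meeting $O_i$ lies in $\Gamma_\infty$. An edge with exactly one end in $O_i$ therefore has its other end at a non-full vertex of $Z_i$. We call it a {\em cut edge}; there are at most $2kC$ cut edges.

The vertices outside $O_i$ span a connected subgraph of $\Sigma$. Indeed, a path from a vertex outside $\Gamma_\infty$ first meets $\Gamma_\infty$ at a non-full vertex, which belongs to $Z_i$.

\subsection{Tracks}

Let $X_H$ be the cover of $X$ corresponding to $H$. Its $1$-skeleton is $\Sigma$. Regard each $2$-cell as a regular Euclidean $n$-gon. Let $P_i\subset X_H$ consist of the closed half-edges at the vertices of $O_i$, together with the convex hull of these half-edges in each polygon.

The frontier of $P_i$ is a finite graph. Its vertices are the midpoints of the cut edges, and its edges are disjoint chords of polygons, one ending on each side of a polygon that is a cut edge. So the frontier has a product neighborhood, with $P_i$ on one side. Its components are called {\em tracks}. The complement $X_H-P_i$ is connected, since each of its points can be joined within it to a vertex outside $O_i$.

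Two tracks have the same {\em type} if there is a homeomorphism between them which commutes with projection to $X$ and matches the sides on which the sets $P_i$ lie. Such a homeomorphism extends to a homeomorphism of neighborhoods commuting with projection. Since a track has at most $2kC$ vertices, only finitely many types occur as $i$ varies.

\begin{lemma}\label{track_lemma}
The frontier $\partial Q$ of a component $Q$ of $P_i$ is a single track. Moreover $\pi_1(\partial Q)$ and $\pi_1(Q)$ have the same image in $H$.
\end{lemma}
\begin{proof}
The connected set $X_H-P_i$ contains $Z_i$, so its fundamental group surjects onto $H$. Hence its preimage $\til R$ in the universal cover is connected. Let $\til Q$ be a component of the preimage of $Q$. If its frontier had two components, we could join them through $\til Q$ and through $\til R$, obtaining a loop which crosses one of them exactly once. This is impossible in a simply connected space. So the preimage of $\partial Q$ in $\til Q$ is connected. Therefore $\partial Q$ is connected, and $\til Q$ and its frontier have the same stabilizer in $H$.
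\end{proof}

In particular $P_i$ has at most $2kC$ components, and at least one is noncompact. For $i<j$ we have $P_j\subset P_i$, and $P_i-P_j$ has compact closure. So each noncompact component of $P_i$ contains a noncompact component of $P_j$. The number of noncompact components is thus nondecreasing, and eventually constant. For large $i$ they form finitely many nested sequences $Q_i\supset Q_{i+1}\supset\cdots$, each of which leaves every compact set.

\subsection{Periodic ends}\label{periodic_subsection}

By the pigeonhole principle there are large $i<j$ so that, in each of these nested sequences, $\partial Q_i$ and $\partial Q_j$ have the same type and $Q_j$ is disjoint from $\partial Q_i$.

Fix one sequence, and let $W$ be the closure of $Q_i-Q_j$. It is compact, because $Q_j$ is the only noncompact component of $P_j$ in $Q_i$. It is connected, because $W\cup Q_j=Q_i$ and $W\cap Q_j=\partial Q_j$ are connected. Let $W_\infty$ be a one-sided infinite chain of copies of $W$, in which $\partial Q_j$ in each copy is glued to $\partial Q_i$ in the next.

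\begin{proposition}\label{periodic_proposition}
The image $K\le H$ of $\pi_1(\partial Q_i)$ is a virtual semi-fiber. Moreover $Q_i$ is homeomorphic to $W_\infty$, by a map which fixes $\partial Q_i$ and commutes with projection to $X$.
\end{proposition}
\begin{proof}
The group $K$ is finitely generated, since $\partial Q_i$ is a finite graph. Move the basepoint to $\partial Q_i$ along a path in $X_H$. A path in $W$ from the basepoint to the corresponding point of $\partial Q_j$ projects to an element $z\in G$. By Lemma~\ref{track_lemma}, the image of $\pi_1(W)$ is $K$. It contains the image of $\pi_1(\partial Q_j)$, transported along this path, which is $zKz^{-1}$. Thus $zKz^{-1}\le K$.

Glue the two tracks bounding $W$ to each other. The result is compact and connected, and maps to $X$ by a local homeomorphism. So it is a finite cover of $X$, with fundamental group $G_0=\langle K,z\rangle$. Intersection number with the glued track is a homomorphism $G_0\to\Z$ which kills $K$ and sends $z$ to $1$. Every element of the ascending HNN extension of $K$ defined by conjugation by $z$ has the form $z^{-a}yz^b$ with $y\in K$. If its image in $G_0$ is trivial, then $a=b$, and so $y=1$. Hence $G_0$ is this HNN extension.

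Next, replace $Q_i$ in $X_H$ by $W_\infty$. Since $W_\infty$ is half of an infinite cyclic cover of the finite cover just constructed, the result is again a connected cover of $X$. Its fundamental group is generated by the image of $\pi_1(X_H-Q_i)$, which is $H$, and by the groups $z^aKz^{-a}\le H$ for $a\ge 0$. So this cover is isomorphic to $X_H$. The isomorphism is the identity on the connected set $X_H-Q_i$, and therefore identifies $W_\infty$ with $Q_i$.
\end{proof}

This proves part (1) of Theorem~\ref{tame_theorem}.

\begin{remark}
For $H$ of infinite index the two alternatives are exclusive. Suppose $H$ contains a virtual semi-fiber $K$, with stable letter $z$. The infinite group $K$ lies in $z^{-a}Hz^a$ for all $a\ge 0$. If $H$ is quasiconvex it has finite height \cite{GMRS}, so $z^a\in H$ for some $a>0$. But $\langle K,z^a\rangle$ has finite index in $G$.
\end{remark}

\subsection{The membership problem}

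Call a based, locally finite labeled graph {\em eventually periodic} if its vertices can be partitioned into finite, possibly empty layers $V_0,V_1,V_2,\dots$ as follows. The basepoint lies in $V_0$; each edge joins vertices in equal or consecutive layers; and there is a label preserving isomorphism from the subgraph spanned by $V_1\cup V_2\cup\cdots$ to the subgraph spanned by $V_2\cup V_3\cup\cdots$ which takes each layer to the next.

Such a graph has a finite description. One can decide whether it is folded and saturated by inspecting finitely many layers, since both conditions involve only paths of length at most $n$.

The graph $\Gamma_\infty$ is eventually periodic. This is trivial if it is finite. Otherwise apply Proposition~\ref{periodic_proposition} to each noncompact component of $P_i$. For $a\ge 1$ let $V_a$ consist of the vertices in the $a$th copy of $W$ in each of these components, and let $V_0$ consist of the finitely many remaining vertices.

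\begin{proof}[Proof of Theorem~\ref{tame_theorem}(2)]
We may assume the input words are reduced. The word problem in $G$ is solved by Dehn's algorithm. Run two searches in parallel. The first enumerates products of the $h_i^{\pm1}$, looking for one equal to $g$. The second enumerates eventually periodic graphs, looking for one such that:
\begin{enumerate}
\item[(a)] it is folded and saturated;
\item[(b)] each $h_i$ labels a loop at the basepoint; and
\item[(c)] no loop at the basepoint of length at most $(2k)^{|g|+n+1}$ has value $g$ in $G$.
\end{enumerate}
Each condition is decidable. If $g\in H$ the first search succeeds. If $g\notin H$ the second succeeds, because $\Gamma_\infty$ satisfies (a)--(c).

It remains to see that the second search cannot succeed when $g\in H$. In a graph satisfying (a) and (b), such a $g$ is the value of a taut loop at the basepoint, by Lemma~\ref{saturated_lemma}. By Lemma~\ref{ladder_lemma}, the lift of this loop to the Cayley graph is an embedded path in the ball of radius $|g|+n$. That ball has at most $(2k)^{|g|+n+1}$ vertices, so (c) fails.
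\end{proof}

The same algorithm works for $r\le k-2$, where $\Gamma_\infty$ is always finite. So with high probability, a random group with more generators than relators has solvable subgroup membership problem.

\end{document}
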